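\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[text={6in,8.6in},centering]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CM}{\mathcal M}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CT}{\mathcal T}
\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\newcommand{\la}{\lambda}
\newcommand{\jt}{\langle\tau\rangle}

\begin{document}

\title[Hardy spaces and waves on two-step groups]{Sharp Hardy space estimates for the wave operator on two-step Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

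\begin{abstract}
Let $L$ be a sub-Laplacian on an arbitrary two-step Carnot group $G$ of topological dimension $d$ and homogeneous dimension $Q$. We find an explicit exponent $p_G>0$ such that, for $0<p\le1$ and $p<p_G$, the operator $(1+L)^{-s/2}e^{\pm i\sqrt L}$ is bounded on the Hardy space $H^p(G)$ if and only if $s\ge (Q-1)(1/p-1)+(d-1)/2$. On Heisenberg groups, M\'etivier groups and their products this covers all $0<p\le 1$. In the same range we determine the sharp order in the Mihlin--H\"ormander theorem on $H^p(G)$. The necessary conditions hold in every step, and an example shows that the restriction $p<p_G$ cannot be removed.
\end{abstract}

\keywords{Hardy spaces, wave operator, sub-Laplacian, twisted Laplacian, spectral multipliers}
\subjclass[2020]{Primary 42B30, 35L05; Secondary 42B15, 22E30}
\maketitle

\section{Introduction and Main results}

On $\R^d$ the fixed-time theory of the wave equation is complete in the scale of Hardy spaces. A.~Miyachi \cite{Mi} showed that $(1-\Delta)^{-s/2}e^{\pm i\sqrt{-\Delta}}$ is bounded on $H^p(\R^d)$, $0<p<\infty$, exactly when $s\ge(d-1)|1/p-1/2|$; see also \cite{Pe,SSS}. Recently R.~Basak and K.~Jotsaroop \cite{BJ} proved an $H^p\to L^p$ estimate with the same loss for the twisted Laplacian on $\C^n$. They point out that, for $p<1$, sharp estimates had been available only on Euclidean spaces and compact Lie groups.

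All these operators are elliptic. Twisted Laplacians are the fibres of sub-Laplacians on two-step groups, and in this article we treat the sub-Laplacians themselves. Magnetic fields of every strength and direction are then present at once, and the answer is no longer Euclidean.

Let $G=\R^{d_1}\times\R^{d_2}$ be a two-step Carnot group, with the law
\[
(x,u)(x',u')=\big(x+x',\,u+u'+\tfrac12[x,x']\big),\qquad \mu\cdot[x,x']=J_\mu x\cdot x'.
\]
Here $\mu\mapsto J_\mu$ is an injective linear map from $\R^{d_2}$ into the skew-symmetric matrices. Let $X_1,\dots,X_{d_1}$ be the left-invariant vector fields which equal $\partial_{x_j}$ at the origin, and let $L=-\sum X_j^2$. Every homogeneous sub-Laplacian in step two has this form. Put
\[
d=d_1+d_2,\qquad Q=d_1+2d_2,\qquad r_G=\min_{\mu\ne0}\operatorname{rank}J_\mu\ge2 .
\]
The Hardy space $H^p(G)$ of Folland and Stein \cite{FS} is defined by
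\[
\|f\|_{H^p}=\|\CM f\|_p<\infty,\qquad \CM f=\sup_{\theta>0}|e^{-\theta L}f| .
\]
The critical exponents for $0<p\le1$ turn out to involve both dimensions:
\[
s(p)=(Q-1)\Big(\frac1p-1\Big)+\frac{d-1}2,\qquad \sigma(p)=Q\Big(\frac1p-1\Big)+\frac d2 .
\]
In Definition \ref{def:metric} we attach to $G$ a number $p_G$, the exponent of convergence of an explicit integral. It satisfies
\begin{equation}\label{eq:pG}
p_G\ \ge\ \frac{2r_G}{r_G+d_2}\ \ge\ \frac4{d_2+2},\qquad p_{G_1\times G_2}=\min(p_{G_1},p_{G_2}).
\end{equation}
A M\'etivier group is one with $r_G=d_1$. In that case $\mu\mapsto J_\mu x$ embeds $\R^{d_2}$ in $x^\perp$ for $x\neq 0$, so $d_2<r_G$. Hence $p_G>1$ on all Heisenberg groups, all M\'etivier groups and all their products. Our main result is the following.

\begin{mainthm}\label{thm:wave}
Let $G$ be any two-step Carnot group and let $0<p\le1$. If $p<p_G$ and $s\ge s(p)$, then $(1+t^2L)^{-s/2}e^{\pm it\sqrt L}$ is bounded on $H^p(G)$, uniformly in $t>0$. Without the assumption $p<p_G$, the same holds for
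\begin{equation}\label{eq:general}
s>s(p)+\Big(\frac{d_2}2-r_G\Big(\frac1p-\frac12\Big)\Big)_+ .
\end{equation}
\end{mainthm}

\begin{mainthm}\label{thm:mult}
Let $G$ be any two-step Carnot group, $0<p\le1$, $p<p_G$ and $\sigma>\sigma(p)$. Let $\psi$ be the dyadic cutoff of Section \ref{sec:prelim}. If $\sup_{t>0}\|\psi F(t\,\cdot)\|_{L^2_\sigma(\R)}<\infty$, then $F(\sqrt L)$ is bounded on $H^p(G)$.
\end{mainthm}

Neither exponent can be lowered, on any group.

\begin{mainthm}\label{thm:sharp}
Let $L$ be a sub-Laplacian on a Carnot group of arbitrary step and let $0<p\le1$.
\begin{enumerate}
\item[(i)] If $(1+L)^{-s/2}e^{i\sqrt L}$ is bounded from $H^p$ to $L^p$, then $s\ge s(p)$.
\item[(ii)] If $\|F(\sqrt L)\|_{H^p\to L^p}\lesssim\|F\|_{L^2_\sigma}$ for all smooth $F$ supported in $[1/2,2]$, then $\sigma\ge\sigma(p)$.
\end{enumerate}
\end{mainthm}

For example, on the Heisenberg group $\mathbb H^n$ the sharp loss is $(2n+1)/p-n-1$ for every $0<p\le1$. Interpolation with $L^2$ gives the next statement.

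\begin{corollary}\label{cor:Lp}
Let $1<p<\infty$. If $p_G>1$, then $(1+L)^{-s/2}e^{\pm i\sqrt L}$ is bounded on $L^p(G)$ for $s\ge(d-1)|1/p-1/2|$. If $d_2\le r_G$, and in particular whenever $d_2\le2$, it is bounded for $s>(d-1)|1/p-1/2|$.
\end{corollary}

We do not determine the sharp loss on every group when $p_G\le p\le1$. It can exceed $s(p)$ in that range, and both \eqref{eq:pG} and \eqref{eq:general} are attained in the following example.

\begin{proposition}\label{prop:N32}
Let $G$ be the free two-step group on three generators and let $0<p\le1$. The infimum of those $s$ for which $(1+L)^{-s/2}e^{i\sqrt L}$ is bounded on $H^p(G)$ is $\max(8/p-11/2,\ 6/p-3)$. It equals $s(p)$ exactly when $p\le4/5$.
\end{proposition}

\begin{remark}
We compare these statements with earlier work.
\begin{enumerate}
\item[(i)] For $p<1$, the general theory of operators with Gaussian heat kernel bounds gives the order $Q(1/p-1/2)$, both for waves \cite{BDD} and for multipliers \cite{DY}. This exceeds $\sigma(p)$ by $d_2/2$, and $s(p)$ by $d_2/2+1/p-1/2$. We know of no earlier sharp result for $p<1$ on a nonabelian Carnot group.
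\item[(ii)] For $p\geq1$, the loss $(d-1)|1/p-1/2|$ was obtained up to the endpoint by D.~M\"uller and E.~M.~Stein \cite{MSt} on $\mathbb H^n$. D.~M\"uller and A.~Seeger \cite{MSe} reached the endpoint on groups of Heisenberg type. Their Hardy space estimate uses an isotropic local $h^1$ space, which is not dilation invariant. Theorem \ref{thm:wave} shows that $H^1(G)$ can be used instead.
\item[(iii)] A.~Martini and D.~M\"uller \cite{MM24} treated M\'etivier groups for $p\ge1$, up to the endpoint. They ask about the endpoint and about wider classes of two-step groups. Corollary \ref{cor:Lp} addresses both questions.
\item[(iv)] For $p=1$ the exponents in Theorem \ref{thm:sharp} are those of the lower bounds in \cite{MM16,MMN}. Our proof is different and rests on the small-time asymptotics of the heat kernel.
\end{enumerate}
\end{remark}

As in \cite{MSe,BJ}, we subordinate the wave operator to Schr\"odinger groups. Their kernels are singular at caustics, so we rewrite them as exact superpositions of Gaussians, in the manner of Herman and Kluk \cite{HK}. Complex phases were used for the same purpose in \cite{LSV,MM24}. The new ingredient is a metric on the space of magnetic fields in which this representation is uniformly smooth, no matter how the eigenvalues of $J_\mu$ collide or vanish. It dictates a second decomposition of the type introduced in \cite{SSS}. The total size of the pieces is then controlled by a counting argument from real algebraic geometry.

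The paper is arranged as follows. Section \ref{sec:prelim} collects known facts and Section \ref{sec:metric} introduces the metric. Theorems \ref{thm:wave} and \ref{thm:mult} are proved in Section \ref{sec:wave}. Section \ref{sec:sharp} contains the lower bounds, and the proofs of two technical lemmas are in Section \ref{sec:app}.

\medskip\noindent\textbf{Notations:} $A\lesssim B$ means $A\le CB$ with $C$ independent of the frequency parameters and of the functions being estimated, and $A\simeq B$ means $A\lesssim B\lesssim A$. The letter $\varepsilon$ denotes a positive number which may change from line to line. On $\C^{d_1}$ we write $x\cdot y$ for the bilinear product and $(x,y)$ for the Hermitian one.

\section{Preliminaries}\label{sec:prelim}

For $g=(x,u)$ we put $|g|=\max(|x|,|u|^{1/2})$, $B(r)=\{|g|\le r\}$ and $t\cdot g=(tx,t^2u)$. The kernel $k$ of a left-invariant operator $T$ is defined by $Tf(g)=\int f(h)k(h^{-1}g)\,dh$. We fix a real $\psi\in C_c^\infty(1/2,2)$ with $\sum_{j\in\Z}\psi(2^{-j}\rho)=1$ for $\rho>0$, and $\tilde\psi\in C_c^\infty(1/4,4)$ equal to $1$ on $[1/2,2]$.

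\subsection{Hardy spaces}
The following facts hold on every Carnot group.
\begin{enumerate}
\item[(H1)] If $F$ is a Schwartz function on $[0,\infty)$, the kernel of $F(L)$ is a Schwartz function which depends continuously on $F$ \cite{Hu}.
\item[(H2)] If $\sup_{\rho>0}|\rho^kF^{(k)}(\rho)|<\infty$ for sufficiently many $k$, then $F(\sqrt L)$ is bounded on $H^p$, with norm controlled by these quantities \cite[Theorem 6.25]{FS}. The operator $\CM$ is bounded on $L^2$.
\item[(H3)] Every $f\in H^p$ is a sum $\sum c_ia_i$, convergent in $\mathcal S'$, with $\sum|c_i|^p\lesssim\|f\|_{H^p}^p$. Each $a_i$ is a left translate of an \emph{atom}, that is, a function $a$ supported in some $B(r)$, with $|a|\le r^{-Q/p}$, and orthogonal to all polynomials of homogeneous degree at most $N_0=\lfloor Q(1/p-1)\rfloor$ \cite[Chapters 3 and 4]{FS}.
\end{enumerate}
If $a$ is an atom, $\la r\le1$ and $\chi\in C_c^\infty(0,\infty)$, then (H1) and Taylor's formula give, for every $N$,
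\begin{equation}\label{eq:cancel}
|\chi(\sqrt L/\la)a(g)|\lesssim(\la r)^{\varepsilon}\la^{Q/p}(1+\la|g|)^{-N},\qquad \varepsilon=N_0+1-Q(1/p-1)>0 .
\end{equation}

\subsection{Twisted Laplacians and subordination}
Let $U=-i\nabla_u$. On functions $e^{i\mu\cdot u}f(x)$ the operator $L$ acts as the twisted Laplacian $L_\mu=-(\nabla+\frac i2J_\mu x)^2$, whose spectrum lies in $[\|J_\mu\|,\infty)$. For $\operatorname{Re}z>0$ and $\eta\in C_c^\infty(\R^{d_2})$, the kernel of $e^{-zL}\eta(U)$ is $(2\pi)^{-d_2}\int e^{i\mu\cdot u}\eta(\mu)k_z^\mu(x)\,d\mu$. Here, by Mehler's formula \cite{Cy},
\begin{equation}\label{eq:mehler}
k^\mu_z(x)=(4\pi)^{-d_1/2}\det\Big(\frac{|J_\mu|}{\sinh z|J_\mu|}\Big)^{1/2}\exp\Big(-\frac14|J_\mu|\coth(z|J_\mu|)x\cdot x\Big),
\end{equation}
with a branch of the root that is continuous in $(z,\mu)$. We use the following variant of \cite[Proposition 4.1]{MSe}, proved in Section \ref{sec:app}.

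\begin{lemma}\label{lem:sub}
Fix $c>0$. Let $\la\ge1$ and $1\le t\le2$, and let $m$ range over a bounded set of smooth functions supported in $[1/4,2]$. Then
\[
m(\sqrt L/\la)e^{-it\sqrt L}=\la^{-1/2}\int\beta(\kappa/\la)\,e^{-i\kappa t^2/4}\,e^{-(c\la^{-2}+i/\kappa)L}\,d\kappa+E(L/\la^2).
\]
Here $\beta$ ranges over a bounded set of smooth functions supported in $[1/8,8]$, and every Schwartz seminorm of $E$ on $[0,\infty)$ is $O(\la^{-N})$ for all $N$.
\end{lemma}

\section{A metric on the space of magnetic fields}\label{sec:metric}

For $\tau\in\R^{d_2}$ choose an orthonormal basis $\{e_j\}$ of $\C^{d_1}$ with $J_\tau e_j=ib_je_j$. Put
\[
B_j=1+|b_j|,\quad D_{jk}=1+|b_j-b_k|,\quad A_\tau=I+|J_\tau|,\quad \jt=\max_jB_j\simeq1+|\tau| .
\]

\begin{definition}\label{def:metric}
For $\nu\in\C^{d_2}$ let
\[
|\nu|_\tau^2=(\Gamma_\tau\nu,\nu)=\sum_{j,k}\frac{|(J_\nu e_k,e_j)|^2}{D_{jk}\min(B_j,B_k)} .
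\]
We set $\CJ(\tau)=\det\Gamma_\tau/\det A_\tau$ and
\[
p_G=\sup\Big\{0<p<2:\ \int_{\R^{d_2}}\CJ(\tau)^{1-p/2}\,d\tau<\infty\Big\}.
\]
\end{definition}

The norm does not depend on the basis. The matrix $\Gamma_\tau$ is real, because the weights are symmetric in $j,k$. Since $1\le D_{jk}\min(B_j,B_k)\le2B_jB_k$, we have
\begin{equation}\label{eq:basic}
\jt^{-1}|\nu|\lesssim|\nu|_\tau\lesssim|\nu|,\qquad|\tau|_\tau\lesssim\jt^{1/2},\qquad\|A_\tau^{-1/2}J_\nu A_\tau^{-1/2}\|\lesssim|\nu|_\tau .
\end{equation}
By compactness of the unit sphere, the $r_G$ largest singular values of $J_\tau$ are comparable to $|\tau|$. Hence
\begin{equation}\label{eq:Jsize}
\det A_\tau\gtrsim\jt^{r_G},\qquad \jt^{-Q}\lesssim\CJ(\tau)\lesssim\jt^{-r_G}.
\end{equation}
Fix a large constant $C_1$ depending on $G$. For $M\ge1$ let $I_M(p)$ be the integral of $\CJ^{1-p/2}$ over $\{M/C_1\le\jt\le C_1M\}$. It follows from \eqref{eq:Jsize} that
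\begin{equation}\label{eq:decay}
I_M(p)\lesssim M^{-\varepsilon}\qquad\text{for }p<p_G .
\end{equation}

\begin{proposition}\label{prop:count}
For $0<p<2$ we have $I_M(p)\lesssim M^{pd_2/2-r_G(1-p/2)}\log^{d_2}(2M)$. Moreover \eqref{eq:pG} holds.
\end{proposition}

\begin{proof}
We use three standard properties of semialgebraic sets \cite[Chapters 3, 6, 7]{vdD}. First, $e_j$ and $b_j$ can be chosen as semialgebraic functions of $\tau$. Second, such functions are $C^1$ off a closed null set. Third, the number of isolated points in a fibre of a semialgebraic map $\phi:\R^{d_2}\to\R^{d_2}$ is bounded. By the area formula the last property gives
\begin{equation}\label{eq:area}
\int F(\phi(\tau))\,|\det D\phi(\tau)|\,d\tau\lesssim\int F\qquad(F\ge0).
\end{equation}

Consider the bounded one-forms $\ell_{jk}=(dJ\,e_k,e_j)$ and the weights $w_{jk}=(D_{jk}\min(B_j,B_k))^{-1}$. By the Cauchy--Binet formula,
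\[
\det\Gamma_\tau=\sum_S\Big(\prod_{(j,k)\in S}w_{jk}\Big)\Big|\bigwedge_{(j,k)\in S}\ell_{jk}\Big|^2\lesssim\sum_S\Big|\bigwedge_{(j,k)\in S}w_{jk}\ell_{jk}\Big|,
\]
where $S$ runs over sets of $d_2$ pairs. Differentiating $J_\tau e_k=ib_ke_k$ gives
\[
\ell_{jj}=i\,db_j,\qquad \ell_{jk}=i(b_k-b_j)(de_k,e_j)\quad(j\ne k).
\]
Thus $w_{jj}\ell_{jj}=i\,db_j/B_j$. For $j\ne k$, the form $w_{jk}\ell_{jk}$ is a combination, with bounded coefficients, of the differentials of the real and imaginary parts of the coordinates of $e_k$. These coordinates lie in $[-1,1]$. Expanding the wedge products and applying \eqref{eq:area}, we get
\[
\int_{\jt\le C_1M}\det\Gamma_\tau\,d\tau\lesssim\log^{d_2}(2M).
\]
The bound for $I_M(p)$ now follows from \eqref{eq:Jsize} and H\"older's inequality. Summing over dyadic $M$ gives the first part of \eqref{eq:pG}. On a direct product $J_\tau$, $A_\tau$ and $\Gamma_\tau$ are block diagonal, so $\CJ$ factors. This gives the second part.
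\end{proof}

The norm $|\cdot|_\tau$ has a useful description in terms of resolvents. For $\operatorname{Re}z=\pm1$ put
\[
\Pi_\tau(z)=|z-J_\tau|^{-1/2},\qquad\varpi_\tau(z)=\|\Pi_\tau(z)\|^2,\qquad q_\tau(z)=1+|z|\varpi_\tau(z).
\]
The eigenvalues of $\Pi_\tau$ are $\rho_j^{-1/2}$, where $\rho_j=|z-ib_j|\ge1$. Since $|z|\le\rho_j+|b_j|$ and $|b_j|\le\rho_j+|z|$, we have
\begin{equation}\label{eq:q}
q_\tau\lesssim\jt,\qquad\|A_\tau^{1/2}\Pi_\tau\|^2\lesssim q_\tau .
\end{equation}

\begin{lemma}\label{lem:res}
We have $|\nu|_\tau\simeq\sup_{\operatorname{Re}z=\pm1}q_\tau(z)^{-1/2}\|\Pi_\tau(z)J_\nu\Pi_\tau(z)\|$.
\end{lemma}

\begin{proof}
If $\rho_k\le\rho_j$, then $D_{jk}\le3\rho_j$ and $B_k\le2(\rho_k+|z|)\le2\rho_kq_\tau$. So $D_{jk}\min(B_j,B_k)\le6\rho_j\rho_kq_\tau$ for all $j,k,z$. Conversely, if $B_k\le B_j$ and $z=1+ib_k$, then $\rho_j\rho_kq_\tau\le2D_{jk}B_k$. Now compare the matrix entries.
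\end{proof}

The next lemma says that the metric is slowly varying. Its proof is in Section \ref{sec:app}. Below, $c_0>0$ is a small constant depending only on $G$.

\begin{lemma}\label{lem:slow}
If $\nu$ is real and $|\nu|_\tau\le c_0\jt^{-1/2}$, then $\Gamma_{\tau+\nu}\simeq\Gamma_\tau$ and $A_{\tau+\nu}\simeq A_\tau$ as quadratic forms. In particular $\langle\tau+\nu\rangle\simeq\jt$ and $\CJ(\tau+\nu)\simeq\CJ(\tau)$.
\end{lemma}

We come to the key estimate. Fix $\tau$ and write $J=J_\tau$, $A=A_\tau$. For $\nu\in\C^{d_2}$, $\epsilon\in\C$ and $\zeta=1-i\epsilon$, define
\begin{equation}\label{eq:CS}
\sC=\cosh(\zeta J_{\tau+\nu}),\qquad\sS=\frac{\sinh(\zeta J_{\tau+\nu})}{J_{\tau+\nu}} .
\end{equation}
These are commuting symmetric matrices which are entire in $(\nu,\epsilon)$. Their values $\sC_0,\sS_0$ at $(0,0)$ are real, commute with $A$, and satisfy $\|\sC_0\|+\|A\sS_0\|\lesssim1$.

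\begin{lemma}\label{lem:pert}
Suppose that $\delta:=|\nu|_\tau+|\epsilon|\jt^{1/2}\le c_0\jt^{-1/2}$. Then
\begin{gather}
\|A^{-1/2}(\sC-\sC_0)\|+\|A^{1/2}(\sS-\sS_0)\|\lesssim\delta,\label{eq:first}\\
\sS_0\sC-\sC_0\sS=\Lambda(\nu)+i\epsilon I+O(\delta^2),\label{eq:second}\\
|\det(\sC-2iA\sS)|\simeq1 .\label{eq:amp}
\end{gather}
The matrix $\Lambda(\nu)$ is symmetric, linear in $\nu$, real for real $\nu$, and $\|A^{1/2}\Lambda(\nu)\|\lesssim|\nu|_\tau$.
\end{lemma}

\begin{proof}
Write $\zeta J_{\tau+\nu}=J+J_{\nu'}$, where $\nu'=\nu-i\epsilon\tau-i\epsilon\nu$. By \eqref{eq:basic}, $|\nu'|_\tau\lesssim\delta$.

\emph{Step 1.} Let $f$ be entire, with $|f(z)|\lesssim(1+|z|)^{-1}$ for $|\operatorname{Re}z|\le1$. Put $\Delta f=f(J+J_{\nu'})-f(J)$. We claim that
\begin{equation}\label{eq:f}
\|A^{1/2}\Delta f\|\lesssim\delta,\qquad\|\Delta f-Df(J)J_{\nu'}\|\lesssim\delta^2 .
\end{equation}
On the lines $\operatorname{Re}z=\pm1$ we have $(z-J)^{-1}=\Pi V\Pi$ with $V$ unitary. By Lemma \ref{lem:res} and \eqref{eq:q}, the matrix $Y=\Pi J_{\nu'}\Pi$ satisfies $\|Y\|\lesssim\delta q^{1/2}$, and so $\|Y\|\le1/2$ if $c_0$ is small. Therefore
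\[
(z-J-J_{\nu'})^{-1}=\sum_{n\ge0}\Pi V(YV)^n\Pi .
\]
The same is true with $\nu'$ replaced by $\theta\nu'$, $0\le\theta\le1$. So the spectrum of $J+J_{\nu'}$ lies between the two lines, and $f(J+J_{\nu'})$ is the Cauchy integral over them.

The terms with $n\ge1$, multiplied on the left by $A^{1/2}$, have total norm $O(\delta q\varpi^{1/2})$. The terms with $n\ge2$ have total norm $O(\delta^2q\varpi)$. Finally $\varpi\le1$ and $|f|q\lesssim|z|^{-1}+\varpi$, while
\[
\int(|z|^{-1}+\varpi)\varpi^{1/2}\,|dz|\lesssim\int\Big(|z|^{-3/2}+\sum_j|z-ib_j|^{-3/2}\Big)|dz|\lesssim1 .
\]
This proves \eqref{eq:f}.

\emph{Step 2.} Take $f_1(z)=\sinh z/z$ and $f_2(z)=(\cosh z-1)/z$. Then $\|Af_i(J)\|\lesssim1$ and
\[
\sS-\sS_0=\zeta\,\Delta f_1-i\epsilon\sS_0,\qquad \sC-\sC_0=J\,\Delta f_2+J_{\nu'}f_2(J)+J_{\nu'}\Delta f_2 .
\]
Together with \eqref{eq:basic} and \eqref{eq:f}, this gives \eqref{eq:first}.

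Next let $W=\sS_0\sC-\sC_0\sS=\sS_0(\sC-\sC_0)-\sC_0(\sS-\sS_0)$. The matrix $\sS_0J=\sinh J$ is bounded, and $\|\sS_0J_{\nu'}\Delta f_2\|+\|\epsilon\Delta f_1\|\lesssim\delta^2$. By \eqref{eq:f}, $W$ is therefore a linear function of $(\nu',\epsilon)$ of size $O(|\nu'|_\tau+|\epsilon|)$, up to an error $O(\delta^2)$. Since $|\epsilon\nu|_\tau\le\delta^2$, it is also a linear function of $(\nu,\epsilon)$ up to $O(\delta^2)$. That function must be the differential of $W$ at the origin.

For $\nu=0$ we have $W=\sinh(i\epsilon J)/J$. Hence \eqref{eq:second} holds with $\Lambda(\nu)=\sS_0\dot\sC-\sC_0\dot\sS$, where the dot denotes the derivative at the origin in the direction $\nu$. Differentiating $\sS\sC=\sC\sS$ shows that $\Lambda(\nu)$ is symmetric, and its bound follows from \eqref{eq:first}.

Finally, $\sC_0-2iA\sS_0$ is normal, and its eigenvalues $\cos b_j-2iB_j\sin b_j/b_j$ have modulus between $1$ and $5$. By \eqref{eq:first} it differs from $\sC-2iA\sS$ by $O(\jt^{1/2}\delta)=O(c_0)$. This gives \eqref{eq:amp}.
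\end{proof}

\section{Sharp bounds for oscillatory multipliers on \texorpdfstring{$H^p(G)$}{Hp(G)}}\label{sec:wave}

For $\la\ge1$ take a dyadic partition of unity $1=\sum_M\eta_M(\mu)$, $M=1,2,4,\dots$. Here $\eta_M$ is supported in $|\mu|\le2\la M$, and also in $|\mu|\ge\la M/2$ if $M>1$. Since $L_\mu\ge\|J_\mu\|$, only $M\lesssim\la$ contribute to operators with spectral support in $\sqrt L\le2\la$. We assume $M\lesssim\la$ from now on.

In the next lemma $m$ is as in Lemma \ref{lem:sub}. The function $\eta$ ranges over a bounded set of smooth functions supported in $|\mu|\le2$, and also in $|\mu|\ge1/8$ if $M>1$.

\begin{lemma}\label{lem:kernel}
Let $0<p\le1$ and let $N$ be large. There is a countable family of numbers $\CJ_P>0$ and of real functions $w_P\ge1$, $\Psi_P$ on $G$, depending only on $\la$ and $M$, with the following properties.
\begin{enumerate}
\item[(a)] For $1\le t\le2$, the kernel of $m(\sqrt L/\la)e^{-it\sqrt L}\eta(U/\la M)$ is bounded by a constant times $\sum_PK_P(t,g)+\la^{-N}(1+|g|)^{-N}$, where
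\[
K_P(t,g)=\la^{(d+1)/2}\CJ_P^{-1/2}\,w_P(g)^{-2N}\big(1+\la|\Psi_P(g)-t^2/4|\big)^{-N}.
\]
\item[(b)] $\sum_P\CJ_P^{-p/2}\int_Gw_P^{-Np}\,dg\lesssim I_M(p)$.
\item[(c)] If $|h|\lesssim(\la M)^{-1/2}$, then $w_P(hg)\simeq w_P(g)$ and $|\Psi_P(hg)-\Psi_P(g)|\lesssim|h|\,w_P(g)$.
\end{enumerate}
\end{lemma}

We prove this lemma at the end of the section and first derive the theorems from it.

\subsection{Proof of Theorem \ref{thm:wave}}
For $m$ in a bounded set of smooth functions supported in $[1/2,2]$, put
\[
\CT_{\la,M}f=\CM\big(m(\sqrt L/\la)e^{-i\sqrt L}\eta_M(U)f\big).
\]

\begin{lemma}\label{lem:ball}
Let $0<p\le1$ and $r\ge1/\la$, and put $\varrho=\min(r,(\la M)^{-1/2})$. If $|f|\le1$ and $f$ is supported in a left translate of $B(r)$, then
\begin{equation}\label{eq:ball}
\|\CT_{\la,M}f\|_p^p\lesssim r^Q\la^{ps(p)}(\la\varrho)^{-(Q-1)(1-p)}I_M(p).
\end{equation}
If moreover $p<p_G$, then
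\begin{equation}\label{eq:gain}
\sum_M\|\CT_{\la,M}f\|_p^p\lesssim r^Q\la^{ps(p)}\min(\la r,\la^{1/2})^{-\varepsilon}.
\end{equation}
\end{lemma}

\begin{proof}
Note that $\la\varrho\gtrsim1$. Split $f$ into $O((r/\varrho)^Q)$ pieces supported in left translates of $B(\varrho)$. For \eqref{eq:ball} it then suffices to show that, when $f$ is supported in $B(\varrho)$,
\begin{equation}\label{eq:small}
\|\CT_{\la,M}f\|_p^p\lesssim\varrho^{Qp+1-p}\la^{p(d-1)/2}I_M(p).
\end{equation}

Dilating by $t\in[1,2]$ replaces $(\sqrt L,U)$ by $(t\sqrt L,t^2U)$. The symbols $m(t\rho)e^{-\theta\rho^2}$, $\theta>0$, form a bounded set. So Lemma \ref{lem:kernel}(a) dominates the dilate of $\CT_{\la,M}f$, including the supremum in $\CM$. Averaging over $t$, we find
\[
\|\CT_{\la,M}f\|_p^p\lesssim\sum_P\int_G\int_1^2F_P(t,g)^p\,dt\,dg+\varrho^{Qp}\la^{-Np},
\]
where $F_P(t,g)=\int_{B(2\varrho)}K_P(t,h^{-1}g)\,dh$. The last term is acceptable, since $I_M(p)\gtrsim\la^{-Q}$ by \eqref{eq:Jsize}.

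Fix $P$ and $g$, and let $\omega(t)=1+\varrho^{-1}|\Psi_P(g)-t^2/4|$. By (c), for $h\in B(2\varrho)$,
\[
\omega(t)\lesssim w_P(g)\big(1+\la|\Psi_P(h^{-1}g)-t^2/4|\big).
\]
H\"older's inequality now gives
\[
\int_1^2F_P^p\,dt\lesssim\varrho^{1-p}\Big(\int_1^2F_P\,\omega^{2/p}\,dt\Big)^p\lesssim\varrho^{1-p}\Big(\varrho^Q\la^{(d-1)/2}\CJ_P^{-1/2}w_P(g)^{-N}\Big)^p ,
\]
and \eqref{eq:small} follows from (b).

Since $M^{1/2}\la\varrho\ge\min(\la r,\la^{1/2})$, the bound \eqref{eq:gain} will follow from
\begin{equation}\label{eq:both}
\|\CT_{\la,M}f\|_p^p\lesssim r^Q\la^{ps(p)}(M\la\varrho)^{-\varepsilon}.
\end{equation}
For $p<1$ this is immediate from \eqref{eq:ball} and \eqref{eq:decay}. Let $p=1<p_G$. By (H2) and Bernstein's inequality in the variable $u$,
\[
\|\CT_{\la,M}f\|_2\lesssim\|\eta_M(U)f\|_2\lesssim r^{Q/2}\min(1,\la Mr^2)^{d_2/2}=r^{Q/2}(M/\la)^{d_2/2}(\la\varrho)^{d_2}.
\]
Combine this with \eqref{eq:ball} at the exponent $2/3$. Using $\|\cdot\|_1^2\le\|\cdot\|_{2/3}\|\cdot\|_2$ and $s(2/3)-d_2/2=2s(1)$, we obtain
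\[
\|\CT_{\la,M}f\|_1\lesssim r^Q\la^{s(1)}M^{d_2/4}(\la\varrho)^{-(d_1-1)/4}.
\]
On the other hand, \eqref{eq:ball} and \eqref{eq:decay} give the bound $r^Q\la^{s(1)}M^{-\varepsilon}$. Since $d_1\ge2$, a suitable geometric mean of the two bounds yields \eqref{eq:both}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wave}]
By dilation and complex conjugation it suffices to treat $\mathfrak m(\sqrt L)e^{-i\sqrt L}$, where $\mathfrak m$ is any symbol with $|\mathfrak m^{(k)}(\rho)|\lesssim_k(1+\rho)^{-s-k}$. Put
\[
T_\la=\psi(\sqrt L/\la)\,\mathfrak m(\sqrt L)\,e^{-i\sqrt L},\qquad\la=2,4,8,\dots .
\]
The remaining low frequency part is bounded by (H2). Each $T_\la$ has a Schwartz kernel. By (H3) it is therefore enough to show that $\sum_\la\|\CM T_\la a\|_p^p\lesssim1$ for an atom $a$ supported in $B(r)$. We have $\CM T_\la f\le\la^{-s}\sum_M\CT_{\la,M}f$, with $m(\rho)=\la^s\psi(\rho)\mathfrak m(\la\rho)$. Assume first that $p<p_G$ and $s\ge s(p)$.

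\textbf{Case 1:} $\la r\ge1$. By \eqref{eq:gain}, $\|\CM T_\la a\|_p^p\lesssim(\la r)^{-\varepsilon}+\la^{-\varepsilon}$.

\textbf{Case 2:} $\la r<1$. We have $T_\la a=T_\la\tilde\psi(\sqrt L/\la)a$. By \eqref{eq:cancel}, $\tilde\psi(\sqrt L/\la)a=\sum_if_i$, where each $f_i$ is supported in a translate of $B(1/\la)$ and $\sum_i\|f_i\|_\infty^p\lesssim(\la r)^\varepsilon\la^Q$. Applying \eqref{eq:gain} to each $f_i$ gives $\|\CM T_\la a\|_p^p\lesssim(\la r)^\varepsilon$.

These bounds are summable in $\la$, uniformly in $r$. If instead \eqref{eq:general} holds, then $\la^{p(s(p)-s)}\sum_{M\lesssim\la}I_M(p)\lesssim\la^{-\varepsilon}$ by Proposition \ref{prop:count}. The same argument then applies, with \eqref{eq:ball} in place of \eqref{eq:gain}.
\end{proof}

Only finitely many seminorms of $\mathfrak m$ were used. Corollary \ref{cor:Lp} therefore follows by analytic interpolation between $H^1$ and $L^2$ (see \cite{CW,FS}) and by duality.

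\subsection{Proof of Theorem \ref{thm:mult}}
Expanding in a Fourier series on $[0,2\pi]$, write
\begin{equation}\label{eq:series}
\psi(\rho)F(2^j\rho)=\tilde\psi(\rho)\sum_{n\in\Z}c_{j,n}e^{in\rho},\qquad\sum_n(1+|n|)^{2\sigma}|c_{j,n}|^2\lesssim1 .
\end{equation}
Let $F_{j,l}$ be the part of this series with $2^l\le1+|n|<2^{l+1}$, and let $S_{j,l}=F_{j,l}(2^{-j}\sqrt L)$. By (H2), $\tilde\psi(\sqrt L)(1+n^2L)^{s/2}$ has norm $O((1+|n|)^s)$ on $H^p$. Hence, by Theorem \ref{thm:wave}, $\tilde\psi(\sqrt L)e^{in\sqrt L}$ has norm $O((1+|n|)^{s(p)})$. By H\"older's inequality,
\begin{equation}\label{eq:Sjl}
\|S_{j,l}\|_{H^p\to H^p}\lesssim2^{ls(p)}\Big(\sum_{1+|n|\simeq2^l}|c_{j,n}|^p\Big)^{1/p}\lesssim2^{l(s(p)+1/p-1/2-\sigma)}=2^{-l(\sigma-\sigma(p))}.
\end{equation}

The summation over $j$ follows a standard pattern; compare \cite{Se}. Let $S$ be a finite sum of the $S_{j,l}$ and let $a$ be an atom supported in $B(r)$. Since $\sigma>1/2$, the operators $S$ are uniformly bounded on $L^2$. Hence $\int_{B(Cr)}(\CM Sa)^p\lesssim1$, where $C$ is a fixed large constant. By (H1), the kernel of $e^{-\theta L}S_{j,l}$ is $O(2^{C_Nl}2^{jQ}(1+2^j|g|)^{-N})$, uniformly in $\theta$. We use this directly if $2^jr\ge1$, and together with \eqref{eq:cancel} otherwise, to get
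\[
\int_{G\setminus B(Cr)}(\CM S_{j,l}a)^p\lesssim2^{C'l}\min\big(2^jr,(2^jr)^{-1}\big)^\varepsilon .
\]
A suitable geometric mean of this bound and \eqref{eq:Sjl} is summable in $j$ and $l$. So the operators $S$ are uniformly bounded on $H^p$, and Fatou's lemma completes the proof.\qed

\subsection{Proof of Lemma \ref{lem:kernel}}
Let $c>0$ be a small constant, to be fixed in Step 2. We apply Lemma \ref{lem:sub}. By (H1), the kernel of $E(L/\la^2)\eta(U/\la M)$ is $O(\la^{-N}(1+|g|)^{-N})$. In the main term the complex time is
\[
z=i\zeta/\kappa,\qquad\zeta=1-i\epsilon,\qquad\epsilon=c\kappa\la^{-2}\in[c/8\la,\,8c/\la].
\]

\emph{Step 1: decomposition.} By Lemma \ref{lem:slow}, the norms $c^{-1}(\la+\jt)^{1/2}|\cdot|_\tau$ form a slowly varying metric on $\R^{d_2}$, uniformly in $\la$. By \cite[Theorem 1.4.10]{Ho}, $\R^{d_2}$ has a boundedly overlapping cover by unit balls of this metric, with centres $\tau$. There is a subordinate partition of unity $\{\chi_\tau\}$ whose derivatives are bounded in the corresponding norms.

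Substitute $\mu=\kappa(\tau+\nu)$. Up to a constant, the main term has kernel $\sum_\tau K^\tau$, where
\[
K^\tau(x,u)=\la^{-1/2}\iint e^{i\kappa((\tau+\nu)\cdot u-t^2/4)}\,k_z^{\mu}(x)\,\beta\Big(\frac\kappa\la\Big)\eta\Big(\frac{\mu}{\la M}\Big)\chi_\tau(\tau+\nu)\,\kappa^{d_2}\,d\nu\,d\kappa .
\]
Only centres with $\jt\simeq M\lesssim\la$ occur. For these, the ball is given by $|\nu|_\tau<c'\la^{-1/2}$, with $c'\le c$ and $c'\simeq c$. Fix such a $\tau$ and use the notation of Lemma \ref{lem:pert}.

\emph{Step 2: the phase.} For $v\in\R^{d_1}$ define
\[
\Phi=\sC v\cdot(x-\sS v)+\tfrac i2A(x-2\sS v)\cdot(x-2\sS v),\qquad y=x-2\sS_0v .
\]
We have the identity
\begin{align*}
\sC v\cdot(x-\sS v)={}&\sC_0v\cdot(x-\sS_0v)+(\sS_0\sC-\sC_0\sS)v\cdot v\\
&+(\sC-\sC_0)v\cdot y-(\sC-\sC_0)v\cdot(\sS-\sS_0)v .
\end{align*}
Let $\Omega$ be the complex domain $|\nu|_\tau<2c\la^{-1/2}$, $|\epsilon|<10c/\la$. There $\delta\le Cc\la^{-1/2}$, with $C$ independent of $c$. So Lemma \ref{lem:pert} applies for small $c$, and it gives
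\begin{gather*}
\Phi=\sC_0v\cdot(x-\sS_0v)+\Lambda(\nu)v\cdot v+\Theta,\\
\Theta=i\epsilon|v|^2+\tfrac i2|A^{1/2}y|^2+O\big(\delta|v||A^{1/2}y|+\delta^2|v|^2\big).
\end{gather*}
On the domain of integration $\epsilon\ge c/8\la$, whereas $\delta^2\le C^2c^2/\la$. We can therefore fix $c$ so small that, on this domain,
\begin{equation}\label{eq:Im}
\operatorname{Im}\Phi=\operatorname{Im}\Theta\gtrsim\la^{-1}H,\qquad H:=|v|^2+\la|A^{1/2}y|^2 .
\end{equation}
On all of $\Omega$, the function $\Theta$ is holomorphic and $|\Theta|\lesssim\la^{-1}H$.

\emph{Step 3: removing the caustics.} In the present notation, \eqref{eq:mehler} reads
\[
k_z^\mu(x)=(\kappa/4\pi)^{d_1/2}\det(i\sS)^{-1/2}\exp\big(\tfrac{i\kappa}4\sC\sS^{-1}x\cdot x\big).
\]
Completing the square, with $v'=v-\frac12\sS^{-1}x$, we have
\[
\Phi=\tfrac14\sC\sS^{-1}x\cdot x-\sS(\sC-2iA\sS)v'\cdot v' .
\]
By \eqref{eq:Im} the Gaussian $e^{i\kappa\Phi}$ is integrable in $v$. Evaluating the integral, we get
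\begin{equation}\label{eq:HK}
k_z^\mu(x)=(\kappa/2\pi)^{d_1}\,\mathfrak a\int_{\R^{d_1}}e^{i\kappa\Phi}\,dv,\qquad\mathfrak a^2=\det(\sC-2iA\sS).
\end{equation}
The factor $\mathfrak a$ defined by this identity is continuous in $(\kappa,\nu)$. By \eqref{eq:amp} it is therefore the restriction of a bounded holomorphic function on $\Omega$.

\emph{Step 4: integration by parts.} Define $u_v\in\R^{d_2}$ and $\Psi_v$ by
\[
\nu\cdot u_v=-\Lambda(\nu)v\cdot v,\qquad\Psi_v(x,u)=\tau\cdot u+\sC_0v\cdot(x-\sS_0v).
\]
Insert \eqref{eq:HK} in $K^\tau$, and substitute $\kappa=\la\kappa_1$ and $\kappa\nu=\la^{1/2}\Gamma_\tau^{-1/2}\nu_1$. The new variables range over a fixed compact set. Apart from $\kappa\Theta$, the phase becomes linear:
\[
\kappa_1\la(\Psi_v-t^2/4)+\nu_1\cdot\la^{1/2}\Gamma_\tau^{-1/2}(u-u_v).
\]
We put $e^{i\kappa\Theta}$ into the amplitude. By Cauchy's estimates, \eqref{eq:Im} and \eqref{eq:basic}, each derivative of the amplitude in $(\kappa_1,\nu_1)$ is $O(e^{-\varepsilon H})$. Hence, for every $N'$,
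\begin{equation}\label{eq:Ktau}
|K^\tau|\lesssim\frac{\la^{(d+d_1+1)/2}}{(\det\Gamma_\tau)^{1/2}}\int\frac{e^{-\varepsilon H}\,dv}{\big(1+\la|\Psi_v-t^2/4|+\la^{1/2}|\Gamma_\tau^{-1/2}(u-u_v)|\big)^{N'}}.
\end{equation}

\emph{Step 5: discretisation.} Suppose that $v$ changes by a vector $v'$ with $|A^{-1/2}v'|\lesssim\la^{-1/2}$. Then $|v'|\lesssim1$ and $|A^{1/2}\sS_0v'|\lesssim\la^{-1/2}$, so $1+H$ changes by a bounded factor. Moreover
\begin{align*}
|\Psi_{v+v'}-\Psi_v|&=|\sC_0v'\cdot(y-\sS_0v')|\lesssim\la^{-1}(1+H),\\
|\nu\cdot(u_{v+v'}-u_v)|&=|\Lambda(\nu)(2v+v')\cdot v'|\lesssim\la^{-1/2}|\nu|_\tau(1+H).
\end{align*}
Powers of $1+H$ are absorbed by the exponential. So the integral in \eqref{eq:Ktau} is bounded by a Riemann sum over the lattice $\la^{-1/2}A^{1/2}\Z^{d_1}$, whose covolume is $\la^{-d_1/2}(\det A)^{1/2}$. Let $P$ run over the pairs $(\tau,v)$ with $v$ in this lattice, and put $\CJ_P=\CJ(\tau)$, $\Psi_P=\Psi_v$ and
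\[
w_P(x,u)=1+|v|+\la^{1/2}|A^{1/2}(x-2\sS_0v)|+\la^{1/2}|\Gamma_\tau^{-1/2}(u-u_v)| .
\]
This gives (a).

For (b), observe that $\int w_P^{-Np}\lesssim(1+|v|)^{d-Np}\la^{-d/2}\CJ(\tau)^{1/2}$. Summing over the lattice, the contribution of one centre $\tau$ is at most a constant times
\[
\CJ(\tau)^{(1-p)/2}\la^{-d_2/2}(\det A)^{-1/2}=\CJ(\tau)^{1-p/2}\cdot\la^{-d_2/2}(\det\Gamma_\tau)^{-1/2}.
\]
The last factor is comparable to the volume of the ball centred at $\tau$. So (b) follows from Lemma \ref{lem:slow} and the bounded overlap.

For (c), let $h=(x',u')$ and $g=(x,u)$. Since $\|A\|\lesssim M\lesssim\la$, we have $|A^{1/2}x|\le|Ax|\lesssim w_P(g)$ and $|A^{1/2}x'|\lesssim\la^{-1/2}$. By \eqref{eq:basic},
\[
|\Gamma_\tau^{-1/2}u'|\lesssim M|h|^2\lesssim\la^{-1},\qquad|\Gamma_\tau^{-1/2}[x',x]|\lesssim|A^{1/2}x'||A^{1/2}x|\lesssim\la^{-1/2}w_P(g).
\]
Hence $w_P(hg)\lesssim w_P(g)$, and the reverse inequality follows by using $h^{-1}$. Finally, since $M|h|\lesssim1$,
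\[
|\Psi_P(hg)-\Psi_P(g)|=\big|\tau\cdot u'+\tfrac12J_\tau x'\cdot x+\sC_0v\cdot x'\big|\lesssim|h|\,w_P(g).
\]
This completes the proof of Lemma \ref{lem:kernel}.\qed

\section{Sharpness of the exponents}\label{sec:sharp}

\subsection{Proof of Theorem \ref{thm:sharp}}
Now $G$ has arbitrary step. Let $\ell(g)$ be the Carnot--Carath\'eodory distance from $g$ to the origin, and let $k_\theta$ be the kernel of $e^{-\theta L}$. We need two known facts. First, the kernel of $\cos(t\sqrt L)$ is supported in $\{\ell\le|t|\}$ \cite{Me}. Second, for $g$ in an open dense set,
\begin{equation}\label{eq:BA}
\lim_{\theta\to0}\theta^{d/2}e^{\ell(g)^2/4\theta}k_\theta(g)\in(0,\infty).
\end{equation}
This is the theorem of G.~Ben Arous \cite{BA} (see also \cite{BBN}). It holds at points reached by a unique minimising geodesic which is strictly normal and non-conjugate. Such points contain an open dense set by \cite{Ag}.

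(ii) Suppose that the estimate holds with some $\sigma<\sigma(p)$. We may assume $\sigma\ge0$. Choose $\gamma>0$ with
\[
\sigma+\tfrac12-Q(1/p-1)<\gamma<\tfrac{d+1}2 .
\]
For $R=2,4,8,\dots$ let $W_R(t,g)$ be the kernel of $\psi(\sqrt L/R)\cos(t\sqrt L)$. It satisfies $|W_R|\lesssim R^Q$, and its Fourier transform in $t$ is supported in $R/2\le|\rho|\le2R$.

For every choice of signs, $F(\rho)=\psi(\rho)\sum_{R/2\le n\le5R}\pm\cos n\rho$ has $\|F\|_{L^2_\sigma}\lesssim R^{\sigma+1/2}$. Apply $F(\sqrt L)$ to the kernel of $\tilde\psi(\sqrt L)$, which lies in $H^p$ by (H1). Khintchine's inequality and a dilation give
\[
\Big\|\max_{R/2\le n\le5R}|W_R(n/R,\cdot)|\Big\|_p\lesssim R^{\sigma+1/2-Q(1/p-1)}.
\]
Since $2<\pi$, there is a Schwartz function $\varphi$ with $W_R(t,g)=\sum_nW_R(n/R,g)\varphi(Rt-n)$. By the Borel--Cantelli lemma, for almost every $g$,
\begin{equation}\label{eq:BC}
\sup_{1\le|t|\le4}|W_R(t,g)|\le C_gR^\gamma\qquad\text{for all }R.
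\end{equation}
Fix such a $g$ which also satisfies \eqref{eq:BA} and has $\ell=\ell(g)\in(2,3)$.

We have $e^{-\theta L}=(4\pi\theta)^{-1/2}\int e^{-t^2/4\theta}\cos(t\sqrt L)\,dt$. Following A.~Sikora \cite{Si}, we cut off the Gaussian just before the arrival time. Let $\chi$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For small $\theta$ put
\[
\phi_\theta(t)=\chi(y)\,e^{-\ell y/2-\theta y^2/4},\qquad y=(|t|-\ell)/\theta .
\]
By finite propagation speed,
\[
(4\pi\theta)^{1/2}e^{\ell^2/4\theta}k_\theta(g)=\sum_R\int\phi_\theta(t)W_R(t,g)\,dt+O(\theta),
\]
where the error comes from the low frequencies.

The function $\phi_\theta$ is a sum of two uniformly Schwartz bumps of width $\theta$, centred at $\pm\ell$. In the $R$-th term we may replace it by a smooth projection to frequencies comparable to $R$. This projection has $L^1$ norm $O(\theta(1+R\theta)^{-N})$. Its $L^1$ norm outside $\{1\le|t|\le4\}$ is $O(\theta R^{-N})$. By \eqref{eq:BC} the sum is $O(\theta^{1-\gamma})$. This contradicts \eqref{eq:BA}, because $\gamma<(d+1)/2$.

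(i) Suppose that the wave estimate holds with loss $s$. The argument in \eqref{eq:series} and \eqref{eq:Sjl} then gives the hypothesis of (ii) for every $\sigma>s+1/p-1/2$. Hence $s\ge\sigma(p)-1/p+1/2=s(p)$.\qed

\subsection{Proof of Proposition \ref{prop:N32}}
Here $d_1=d_2=3$ and $J_\mu x=\mu\times x$. So $r_G=2$ and $s(p)=8/p-11/2$, and the right side of \eqref{eq:general} is $\max(8/p-11/2,\,6/p-3)$. By Theorems \ref{thm:wave} and \ref{thm:sharp}, it remains to show that boundedness forces $s\ge6/p-3$.

Take a nonzero $\alpha\in C_c^\infty((1,2)^2)$ and put
\[
f(x,u)=\int_{S^2}\iint\alpha(b,\xi)\,e^{ib\,\omega\cdot u+i\xi\,\omega\cdot x-b|\omega\times x|^2/4}\,db\,d\xi\,d\omega .
\]
The integrand is an eigenfunction of $L$ with eigenvalue $b+\xi^2$. So $f$ is a nonzero Schwartz function with $L$-spectrum in $[2,6]$. By (H1), $\|(1+t^2L)^{s/2}f\|_{H^p}\lesssim t^s$ for $t\ge1$.

The function $f_t=e^{it\sqrt L}f$ is obtained by inserting the factor $e^{it\sqrt{b+\xi^2}}$. If $|x|\le t/10$, integration by parts in $\xi$ gives $|f_t|\lesssim t^{-3}$. In general, since $\sqrt{b+\xi^2}$ has nondegenerate Hessian, the integral in $(b,\xi)$ is $O(t^{-1}e^{-|\omega\times x|^2/8})$. Integrating over $\omega$ gives $|f_t|\lesssim t^{-1}|x|^{-2}$. Thus $\|f_t\|_\infty\lesssim t^{-3}$.

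Since $\|f\|_2^2=\|f_t\|_2^2\le\|f_t\|_p^p\|f_t\|_\infty^{2-p}$, we obtain $\|f_t\|_p\gtrsim t^{6/p-3}$. On the other hand, boundedness with loss $s$ and a dilation give $\|f_t\|_p\lesssim t^s$. Now let $t\to\infty$.\qed

\section{Appendix}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:sub}]
By Fourier inversion,
\[
m(\sqrt L/\la)e^{-it\sqrt L}=\int\phi(\varsigma)\,e^{-(c\la^{-2}+i\varsigma)L}\,d\varsigma,
\]
where
\[
\phi(\varsigma)=\frac{\la^2}\pi\int m(\rho)e^{c\rho^2}\rho\,e^{i\la(\la\varsigma\rho^2-t\rho)}\,d\rho .
\]
The critical point $\rho=t/(2\la\varsigma)$ can lie in $[1/4,2]$ only if $\la\varsigma\in[1/4,4]$. Take $\chi\in C_c^\infty(1/8,8)$ equal to $1$ on $[1/6,6]$. By stationary phase, $\chi(\la\varsigma)\phi(\varsigma)=\la^{3/2}e^{-it^2/4\varsigma}\beta_0(\la\varsigma)$, with $\beta_0$ bounded in $C^\infty$. The substitution $\varsigma=1/\kappa$ gives the main term. On the support of $1-\chi(\la\,\cdot)$, integration by parts gives $|\phi(\varsigma)|\lesssim\la^2(\la+\la^2|\varsigma|)^{-N}$. This part defines $E$, and its decay at infinity is supplied by the factor $e^{-cL/\la^2}$.
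\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:slow}]
The hypothesis gives $|(J_\nu e_k,e_j)|\le c_0D_{jk}^{1/2}$. Let $e'$ be a unit eigenvector of $J_{\tau+\nu}$ with eigenvalue $ib'$. Put $a_j=|(e',e_j)|$ and $\sigma_j=1+|b'-b_j|$. We have $i(b'-b_j)(e',e_j)=(J_\nu e',e_j)$ and $D_{jk}\le2\sigma_j\sigma_k$. Hence
\[
\sigma_ja_j\le1+2c_0\,\sigma_j^{1/2}\sum_k\sigma_k^{1/2}a_k .
\]
For small $c_0$ this implies $a_j\le2\sigma_j^{-1/2}$.

If $\operatorname{Re}z=\pm1$, the ratio $|z-ib'|/|z-ib_j|$ lies between $\sigma_j^{-1}$ and $\sigma_j$. So $\Pi_{\tau+\nu}(z)\Pi_\tau(z)^{-1}$ and $\Pi_{\tau+\nu}(z)^{-1}\Pi_\tau(z)$ have bounded entries with respect to the two eigenbases, uniformly in $z$. It follows that $q_{\tau+\nu}\simeq q_\tau$, and that $\|\Pi_{\tau+\nu}Y\Pi_{\tau+\nu}\|\simeq\|\Pi_\tau Y\Pi_\tau\|$ for every matrix $Y$. Lemma \ref{lem:res} now gives $\Gamma_{\tau+\nu}\simeq\Gamma_\tau$. Since $A_\tau\simeq\Pi_\tau(1)^{-2}$, we also get $A_{\tau+\nu}\simeq A_\tau$.
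\end{proof}

\end{document}
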